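\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,array}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Hyp}{{\rm H}^3}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\Hull}{{\rm Hull}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{dfn}{Definition}

\newcommand{\Pf}{\noindent{\em Proof}. }
\newcommand{\EPf}{\hfill$\Box$\medskip}

\title{A closed dilogarithm formula for imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a closed formula, valid for every imaginary quadratic field $K$, which expresses $\zeta_K(2)$ as a finite sum of Bloch--Wigner dilogarithms of elements of $K$. The sum runs over the representations of the discriminant by one quadratic form in five variables which lie in two fixed simplicial cones. As an application we write down an element of the Bloch group of $K$ which corresponds to $|K_2(\OO_K)|$ times a generator of $K_3(\OO_K)$ modulo torsion. Such elements were previously obtained one field at a time, by computing a tessellation of hyperbolic space.
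\end{abstract}

\section{Introduction}

Special values of the zeta function of a quadratic field admit finite expressions of two different kinds. Those of the first kind are cyclotomic, and come from expanding the character $\chi$ of the field in a finite Fourier series. Those of the second kind never leave the field: they are sums over the integer points of a quadric which satisfy a fixed set of linear inequalities. For a real quadratic field $K$ of discriminant $\Delta$ the basic examples are
$$
\sqrt{\Delta}\,L(1,\chi)=\sum_{\substack{b^2-4ac=\Delta\\ a,c>0,\ b>a+c}}\log\frac{b+\sqrt\Delta}{2a},
\qquad\qquad
\zeta_K(-1)=\frac1{60}\sum_{\substack{b^2+4ac=\Delta\\ a,c>0}}a .
$$
The first combines Dirichlet's class number formula with the theory of reduced forms (see \cite{Z1}). The second is due to Siegel (\cite{Si}, see also \cite{Z2}), and is equivalent to a formula for $\zeta_K(2)$.

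When $K$ is imaginary, of discriminant $-d$, the value $\zeta_K(2)=\zeta(2)L(2,\chi)$ involves the Bloch--Wigner dilogarithm $D$. The cyclotomic formula is elementary:
\begin{equation}\label{cyclo}
\sqrt d\,L(2,\chi)=\sum_{k=1}^{d-1}\chi(k)\,D(e^{2\pi ik/d}).
\end{equation}
Humbert (\cite{H}) showed that $\zeta_K(2)$ is, up to an elementary factor, the covolume of the Bianchi group $\PSL(2,\OO_K)$. From this Zagier (\cite{Z3}) deduced that $\sqrt d\,L(2,\chi)$ is also a rational combination of dilogarithms of elements of $K$ itself. The same follows from the work of Bloch, Borel and Suslin on $K_3$ (\cite{Bl}, \cite{Bo}, \cite{Su}). For example (see \cite{Z4}),
\begin{equation}\label{seven}
\zeta_{\Q(\sqrt{-7})}(2)=\frac{4\pi^2}{21\sqrt7}\left(2D\Bigl(\frac{1+i\sqrt7}{2}\Bigr)+D\Bigl(\frac{-1+i\sqrt7}{4}\Bigr)\right).
\end{equation}

These existence theorems do not say which elements of $K$ occur, and finding them amounts to writing down a non-torsion class in $K_3(K)$. This has been done for one field at a time. Fundamental domains and ideal tessellations for individual Bianchi groups were computed by Bianchi, Swan, Cremona and Yasaki among others (\cite{Bi}, \cite{Sw}, \cite{Cr}, \cite{Y}), and Borwein and Broadhurst (\cite{BB}) obtained identities of type (\ref{seven}) from volumes of link complements. The strongest result in this direction is that of Burns, de Jeu, Gangl, Rahm and Yasaki (\cite{BJGRY}). They give an algorithm which starts from the perfect binary Hermitian forms over $K$ and returns an element of index $|K_2(\OO_K)|$ in $K_3(\OO_K)$ modulo torsion, and they determine generators for all $d\leqslant1000$. There are also general constructions which use elliptic curves with complex multiplication, such as the recent one of Sato (\cite{Sa}), but like (\ref{cyclo}) they use arguments in a larger field. We know of no formula with arguments in $K$ which covers all imaginary quadratic fields.

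In this paper we find such a formula. Consider the integer solutions of
\begin{equation}\label{quadric}
a^2+b^2+c^2-2ab-2bc-2ca-4mn=-d.
\end{equation}
We prove (Corollary~\ref{zeta}) that for every imaginary quadratic field
\begin{equation}\label{main}
\begin{aligned}
\frac{d^{3/2}\zeta_K(2)}{16\pi^2}\ =\ &
\sideset{}{^*}\sum_{\substack{a\leqslant b\leqslant c\leqslant a+m\\ n\leqslant m\leqslant n+a,\ \ am\neq0}} D\Bigl(\frac{a+b-c+i\sqrt d}{2a}\Bigr)\\
&+\sideset{}{^*}\sum_{\substack{a\leqslant b\leqslant c\leqslant a+n\\ n\leqslant m\leqslant n+b,\ \ bn\neq0}} D\Bigl(\frac{b\,(b-a-c+i\sqrt d)}{2mn}\Bigr).
\end{aligned}
\end{equation}
Both sums are finite and all their terms are positive. The star means that a solution for which some of the inequalities are equalities is counted with a fractional weight; this is the solid angle of the cone at that point, and it equals $1/24$ times the entry of Table~\ref{weights}. The same sums give the covolume of $\PSL(2,\OO)$ for every imaginary quadratic order $\OO$ (Theorem~\ref{volume}). They also define an element of the Bloch group of $K$ (Theorem~\ref{bloch}), and so give in closed form the class in $K_3(K)\otimes\Q$ that is computed algorithmically in \cite{BJGRY} (Corollary~\ref{kthree}). We do not address the further problem of dividing this element by $|K_2(\OO_K)|$ in the integral Bloch group.

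The method is to treat all the Bianchi groups at once. The imaginary part of the determinant makes $\OO_K^2\subset\C^2$ a unimodular symplectic lattice, and such lattices form a single homogeneous space of ${\rm Sp}(4,\R)$. To each of them we attach a family of ideal tetrahedra in hyperbolic space, selected by the inequalities in (\ref{main}). For a generic lattice these tetrahedra match along their faces, so they cover hyperbolic space with constant multiplicity. By ergodicity this multiplicity is the same for almost all lattices. We then specialize to $\OO_K^2$, and read off the multiplicity from the case $d=3$.

Several of the ingredients have precedents. The left side of (\ref{quadric}) is, after a change of variables, Humbert's invariant of a singular relation on an abelian surface, and Lemma~\ref{orbits} below is a variant of Bhargava's description of rank two modules by pairs of alternating forms (\cite{Bh}). We found the two cones by examining minimal vectors of symplectic lattices, a subject developed by Bavard (\cite{Ba}) and, from the dual point of view, by MacPherson and McConnell (\cite{MM}); the proofs do not use that theory. The matching of faces is similar in spirit to Merel's treatment of Heilbronn matrices (\cite{Me}). Counting lattice points by solid angles goes back to Macdonald (\cite{Ma}), and sums over polyhedral cones in an indefinite quadratic space are studied in \cite{ABMP} and \cite{FK}.

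Section 2 sets up symplectic lattices, the two cones and their weights. Section 3 contains the combinatorial core of the argument, the pairing of faces for a generic lattice. We derive the volume formula in Section 4 and its consequences for $K_3$ in Section 5. An appendix lists the terms of (\ref{main}) for the first few fields.

\section{Symplectic lattices and reduced tetrahedra}

\subsection{Ideal tetrahedra and the dilogarithm}

For $e,e'\in\C^2$ we write $[e,e']=\det(e,e')$. We realize hyperbolic space $\Hyp$ as the set of positive definite Hermitian $2\times2$ matrices of determinant $1$, on which $g\in\SL(2,\C)$ acts by $P\mapsto gPg^*$. A nonzero vector $e$ defines a point of $\partial_\infty\Hyp=\PP^1(\C)$. The convex hull of four such points is
$$\Hull(e_0,\dots,e_3)=\Bigl\{P\in\Hyp\ \Big|\ P=\sum c_je_je_j^*\ \text{ with all } c_j\geqslant0\Bigr\}.$$
If the four points are distinct, an element of $\SL(2,\C)$ sends them to $\infty,0,1,z$, where
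$$z={\rm cr}(e_0,e_1,e_2,e_3)=\frac{[e_3,e_1][e_2,e_0]}{[e_3,e_0][e_2,e_1]}.$$
The hull is then an ideal tetrahedron, whose orientation is the sign of ${\rm Im}\,z$ and whose volume is $|D(z)|$. Here $D(z)={\rm Im}\,{\rm Li}_2(z)+\arg(1-z)\log|z|$. This function is positive on the upper half-plane and satisfies $D(\bar z)=D(1/z)=-D(z)$; see \cite{Z4}.

The proof of (\ref{main}) relies on the following two classical theorems.

\begin{thm}[\cite{H}, see also Chapter 7 of \cite{EGM}]\label{humbert}
If $K$ is an imaginary quadratic field of discriminant $-d$, then $\vol(\PSL(2,\OO_K)\backslash\Hyp)=d^{3/2}\zeta_K(2)/4\pi^2$.
\end{thm}

\begin{thm}[\cite{Mo}]\label{moore}
Let $G$ be a connected simple Lie group with finite center, $L$ a lattice in $G$ and $H$ a closed noncompact subgroup of $G$. Then every $H$-invariant measurable function on $G/L$ is constant almost everywhere.
\end{thm}

\subsection{Frames and their coordinates}\label{frames}

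Fix a real number $d>0$, and give the real vector space $\C^2$ the symplectic form
$$\omega(e,e')=\frac{2}{\sqrt d}\,{\rm Im}\,[e,e'].$$
Its automorphism group $G\simeq{\rm Sp}(4,\R)$ contains $\SL(2,\C)$.

\begin{dfn}
A \emph{frame} is a real basis $F=(u,v,r,s)$ of $\C^2$ such that $\omega(u,v)=\omega(r,s)=\varepsilon\in\{\pm1\}$ and $\omega$ vanishes on the other four pairs. A \emph{symplectic lattice} is the $\Z$-span $\Lambda$ of a frame, and the \emph{frames of $\Lambda$} are the frames which span it.
\end{dfn}

The \emph{coordinates} $x(F)=(a,b,c,m,n)\in\R^5$ of a frame, and two auxiliary quantities $p,h$, are defined by
$$a=[r,v],\quad b=[s,u],\quad m=[r,u],\quad n=[v,s],\quad p=[u,v]=\frac{h+\varepsilon i\sqrt d}{2},\quad c=a+b-h.$$
We put
$$Q(a,b,c,m,n)=4mn+4ab-(a+b-c)^2,\qquad \mathcal Q=\{x\in\R^5\ |\ Q(x)=d\}.$$
Thus $\mathcal Q$ is the quadric (\ref{quadric}), and $Q$ is symmetric in $a,b,c$.

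\begin{lem}\label{coords}
Every frame satisfies $x(F)\in\mathcal Q$, and
\begin{equation}\label{cramer}
pr=au-mv,\qquad ps=-nu-bv,\qquad [r,s]=-\bar p,\qquad |p|^2=ab+mn.
\end{equation}
Conversely, every pair $(\varepsilon,x)\in\{\pm1\}\times\mathcal Q$ comes from a frame, which is unique up to a unique element of $\SL(2,\C)$.
\end{lem}

\Pf The first two relations are Cramer's rule. They give $[r,s]=-\bar p\,(ab+mn)/|p|^2$. Hence the condition $\omega(r,s)=\omega(u,v)$ is equivalent to $|p|^2=ab+mn$, that is, to $Q(x)=d$. Conversely, given $(\varepsilon,x)$, the pairs $(u,v)$ with $[u,v]=p$ form a free orbit of $\SL(2,\C)$, and the first two relations complete each of them to a frame. \EPf

The group $G$ acts simply transitively on the frames with $\varepsilon=1$. For such a frame $F_0$, Lemma~\ref{coords} therefore identifies the manifold $G$ with $\SL(2,\C)\times\mathcal Q$, the second projection being $g\mapsto x(gF_0)$.

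The coordinates of a frame are linear in the values of the bilinear form ${\rm Re}\,[\cdot,\cdot]$ on its vectors, and they determine these values linearly. So if $F$ and $F_0$ are frames of the same lattice, there is a rational $5\times5$ matrix $M_F$ with
\begin{equation}\label{linear}
x(gF)=M_F\,x(gF_0)\qquad\text{for all } g\in G.
\end{equation}
This matrix maps $\mathcal Q$ to itself, so it preserves $Q$. We call a symplectic lattice \emph{generic} if the five coordinates of one (hence each) of its frames are linearly independent over $\Q$. For any $\Lambda$, the lattice $g\Lambda$ is generic for almost every $g\in G$.

We will need the following changes of frame. Their effect on the coordinates is found by expanding the determinants with (\ref{cramer}); for instance $[s+v,u-r]=a+b-p-\bar p=c$.
\begin{equation}\label{moves}
\begin{array}{l@{\qquad}l}
\iota F=(u,\,-v,\,r,\,-s) & x(\iota F)=(-a,-b,-c,m,n)\\
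\tau F=(u,\,v,\,r,\,s+r) & x(\tau F)=(a,b+m,c+m,m,n-a)\\
\sigma F=(u-r,\,-v,\,-r,\,s+v) & x(\sigma F)=(a,c,b,-m,-n)\\
\rho F=(s,\,u-r,\,s+v,\,-u) & x(\rho F)=(c,b,a,n,m)\\
\gamma F=(-r,\,-v-s,\,u-r,\,v) & x(\gamma F)=(c,a,b,m,n)
\end{array}
\end{equation}
Of these, $\iota$ and $\sigma$ change the sign $\varepsilon$ and the others preserve it.

\subsection{The two cones and their weights}\label{cones}

Define two simplicial cones in $\R^5$ by
$$\CC_A:\ \ a\leqslant b\leqslant c\leqslant a+m,\quad n\leqslant m\leqslant n+a;\qquad\qquad
\CC_B:\ \ a\leqslant b\leqslant c\leqslant a+n,\quad n\leqslant m\leqslant n+b.$$
For each cone we write the five inequalities, in the order shown, as $\ell_1\geqslant0,\dots,\ell_5\geqslant0$. The two sums $\ell_1+\ell_2+\ell_3$ and $\ell_4+\ell_5$ are equal to $m$ and $a$ for $\CC_A$, and to $n$ and $b$ for $\CC_B$. A point of the cone is \emph{degenerate} if one of the two sums vanishes there. To a nondegenerate point we attach the following element of the upper half-plane:
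$$z_A(x)=\frac{a+b-c+i\sqrt d}{2a},\qquad\qquad z_B(x)=\frac{b\,(b-a-c+i\sqrt d)}{2mn}.$$

\begin{lem}\label{compact}
We have $Q\geqslant a^2+m^2$ on $\CC_A$ and $Q\geqslant2(b^2+n^2)$ on $\CC_B$. In particular both cones meet $\mathcal Q$ in a compact set.
\end{lem}

\Pf On $\CC_A$,
$$Q=4mn+3a^2+2a(b+c-2a)-(c-b)^2\geqslant 4m(m-a)+3a^2-m^2\geqslant a^2+m^2.$$
On $\CC_B$ we have $|a+c-2b|\leqslant c-a\leqslant n$, so
$$Q=4mn+3b^2+2b(a+c-2b)-(c-a)^2\geqslant 3n^2-2bn+3b^2\geqslant2(b^2+n^2).$$
In both cases the nonnegative forms $\ell_j$, which form a basis of the dual space, are bounded on the intersection with $\mathcal Q$. \EPf

Let $\la\cdot,\cdot\ra$ be the indefinite inner product on linear forms which is dual to $-Q$. On the coordinate functions it is given by $\la a,b\ra=\la b,c\ra=\la c,a\ra=\la m,n\ra=-1/2$, all other products (including the squares) being zero.

Call a set of $k\leqslant3$ linearly independent forms \emph{admissible} if its Gram matrix is positive semidefinite with diagonal entries $1$. Two of its members $\ell_j,\ell_l$ make a dihedral angle $\theta_{jl}=\arccos(-\la\ell_j,\ell_l\ra)$. We define the \emph{solid angle} of the set to be
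\begin{equation}\label{angle}
1,\qquad\frac12,\qquad\frac{\theta_{12}}{2\pi},\qquad\frac{\theta_{12}+\theta_{13}+\theta_{23}-\pi}{4\pi}\qquad\quad\text{for } k=0,1,2,3.
\end{equation}
For a Euclidean inner product, (\ref{angle}) is the proportion of the unit ball on which the forms are nonnegative. Our inner product is not Euclidean, but the solid angle remains additive:

\begin{lem}\label{additive}
Let $S_1,\dots,S_N$ be admissible sets with solid angles $\alpha_1,\dots,\alpha_N$, and let $\mathbf 1_j$ be the indicator function of the cone on which all forms in $S_j$ are nonnegative. If $\sum c_j\mathbf 1_j$ is equal to a constant $c_0$ almost everywhere on $\R^5$, then $\sum c_j\alpha_j=c_0$.
\end{lem}

\Pf Choose a Euclidean inner product $\la\cdot,\cdot\ra_0$ and put $\la\cdot,\cdot\ra_t=(1-t)\la\cdot,\cdot\ra_0+t\la\cdot,\cdot\ra$. For $0\leqslant t<1$ this is positive definite on the span of each $S_j$. Let $\alpha_j(t)$ be given by (\ref{angle}) for $\la\cdot,\cdot\ra_t$, after rescaling the forms to length $1$. It is real analytic on $[0,1)$ and tends to $\alpha_j$ as $t\to1$. For small $t$ the product $\la\cdot,\cdot\ra_t$ is Euclidean, and integration over the unit ball gives $\sum c_j\alpha_j(t)=c_0$. By analyticity this holds on $[0,1)$, and we let $t\to1$. \EPf

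For both cones we have $\la\ell_j,\ell_j\ra=1$, $\theta_{12}=\theta_{13}=\theta_{23}=\pi/3$ and $\theta_{14}=\theta_{24}=\pi/2$. The other angles that we need are
$$(\theta_{34},\theta_{15},\theta_{25},\theta_{35})=\Bigl(\frac{2\pi}3,\frac\pi3,\frac\pi2,\frac\pi2\Bigr)\ \text{ for }\CC_A,\qquad
\Bigl(\frac\pi3,\frac{2\pi}3,\frac\pi3,\frac{2\pi}3\Bigr)\ \text{ for }\CC_B.$$
At a nondegenerate point at most two of $\ell_1,\ell_2,\ell_3$ and at most one of $\ell_4,\ell_5$ vanish. The Gram matrix of the vanishing forms has size at most $3$ and off-diagonal entries in $\{0,\pm1/2\}$, so these forms are an admissible set.

\begin{dfn}
For $X\in\{A,B\}$, the \emph{weight} $w_X(x)$ of a nondegenerate point $x\in\CC_X$ is $24$ times the solid angle of the set of forms $\ell_j$ which vanish at $x$.
\end{dfn}

The weights are the positive integers listed in Table~\ref{weights}.

\begin{table}[ht]
\centering
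{\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|c||c|c|c||c|c|c|}
\hline
 & \multicolumn{3}{c||}{$w_A$} & \multicolumn{3}{c|}{$w_B$}\\
\hline
vanishing forms & none & $\ell_4$ & $\ell_5$ & none & $\ell_4$ & $\ell_5$\\
\hline
none & 24 & 12 & 12 & 24 & 12 & 12\\
$\ell_1$ & 12 & 6 & 4 & 12 & 6 & 8\\
$\ell_2$ & 12 & 6 & 6 & 12 & 6 & 4\\
$\ell_3$ & 12 & 8 & 6 & 12 & 4 & 8\\
$\ell_1,\ell_2$ & 4 & 2 & 1 & 4 & 2 & 2\\
$\ell_1,\ell_3$ & 4 & 3 & 1 & 4 & 1 & 4\\
$\ell_2,\ell_3$ & 4 & 3 & 2 & 4 & 1 & 2\\
\hline
\end{tabular}}
\caption{The weights. Rows record which of $\ell_1,\ell_2,\ell_3$ vanish, and columns which of $\ell_4,\ell_5$.}\label{weights}
\end{table}

\subsection{Reduced cells}

To a frame $F=(u,v,r,s)$ we attach two ordered quadruples of vectors:
$$A(F)=(r,\,u,\,u-r,\,v),\qquad\qquad B(F)=(u,\,v,\,s,\,u-r).$$

\begin{dfn}
A \emph{cell} of a symplectic lattice $\Lambda$ is a triple $C=(\pm F,\eta,X)$, where $\pm F$ is a frame of $\Lambda$ up to overall sign, $\eta\in\{\pm1\}$ and $X\in\{A,B\}$. Its \emph{vertices} are the vectors of $X(F)$, each taken up to sign, and $\Hull(C)$ is their hull. We put $x(C)=\eta\,x(F)$ and $o(C)=\varepsilon\eta$. The cell is \emph{reduced} if $x(C)\in\CC_X$.
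\end{dfn}

We call a reduced cell degenerate if $x(C)$ is; otherwise it has a weight $w(C)=w_X(x(C))$. Up to sign, the determinants of pairs of vertices are $m,a,p,p-a$ for $A(F)$, and $m,n,b,p,p-a,b-\bar p$ for $B(F)$. Hence a reduced cell is degenerate exactly when two of its vertices define the same point of $\PP^1(\C)$. The cross-ratios of $A(F)$ and $B(F)$ are $p/a$ and $b(p-a)/mn$. For a nondegenerate reduced cell this gives
\begin{equation}\label{shape}
{\rm cr}\,X(F)=z_X(x(C))\ \text{ if } o(C)=1,\qquad {\rm cr}\,X(F)=\overline{z_X(x(C))}\ \text{ if } o(C)=-1.
\end{equation}
So $o(C)$ is the orientation of the ordered tetrahedron $X(F)$, and its volume is $D(z_X(x(C)))$.

An element $g\in G$ carries each cell $C$ of $\Lambda$ to a cell $gC$ of $g\Lambda$. The reduced cells form a locally finite family, uniformly in the lattice:

\begin{lem}\label{finite}
Let $U\subset G$ and $\Omega\subset\Hyp$ be compact. Only finitely many cells $C$ of $\Lambda$ have the property that, for some $g\in U$, the cell $gC$ is reduced and $\Hull(gC)$ meets $\Omega$.
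\end{lem}

\Pf There is a $\lambda>0$ such that all nonzero vectors of the lattices $g\Lambda$, $g\in U$, have length at least $\lambda$. By Lemma~\ref{compact} there is an $R$ such that the vertices $e_j$ of any reduced cell satisfy $|[e_j,e_l]|\leqslant R$. Suppose that $P=\sum c_je_je_j^*\in\Omega$, where the $e_j$ are the vertices of $gC$. Taking traces gives $c_j\leqslant{\rm tr}\,P/\lambda^2$. The matrix $P^{-1}$ is the adjugate of $P$, which depends linearly on $P$, so
$$\frac{|e_l|^2}{{\rm tr}\,P}\leqslant e_l^*P^{-1}e_l=\sum_jc_j\,|[e_j,e_l]|^2\leqslant\frac{3R^2\,{\rm tr}\,P}{\lambda^2}.$$
Thus the vertices $gu$ and $gv$ are bounded. So are $gr$ and $gs$, by (\ref{cramer}) and $|p|\geqslant\sqrt d/2$. This leaves finitely many frames of $\Lambda$. \EPf

\subsection{An example: $d=7$}

The bounds of Lemma~\ref{compact} make it easy to list the nondegenerate integer points with $Q=7$. In $\CC_A$ there are two, namely $(1,1,1,1,1)$, where $\ell_1,\ell_2,\ell_4$ vanish, and $(1,2,2,1,0)$, where $\ell_2,\ell_3,\ell_5$ vanish. Both have weight $2$ and $z_A=(1+i\sqrt7)/2$. In $\CC_B$ there is only $(1,1,1,1,1)$, with weight $2$ and $z_B=(-1+i\sqrt7)/2$. Formula (\ref{main}) therefore reads
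$$\frac{7\sqrt7\,\zeta_K(2)}{16\pi^2}=\frac{4}{24}D\Bigl(\frac{1+i\sqrt7}2\Bigr)+\frac2{24}D\Bigl(\frac{-1+i\sqrt7}2\Bigr).$$
Since $D(z)=D(1/\bar z)$, this is (\ref{seven}).

\section{Face pairings}

Throughout this section $\Lambda$ is generic, so two distinct rational linear forms in the coordinates of a frame never take the same value. In particular no reduced cell is degenerate. By a \emph{quadruple} we mean the unordered set of vertices of a cell, and we call it \emph{reduced} if it comes from a reduced cell. A \emph{face} is a three-element subset of a reduced quadruple. Our goal is the following.

\begin{prop}\label{pairing}
Every face lies in exactly two reduced quadruples. Their fourth vertices lie on opposite sides of the circle in $\PP^1(\C)$ through the face.
\end{prop}

Say that two vectors are \emph{linked} if $\omega$ does not vanish on them. In $A(F)$ the vector $r$ is linked to nothing, and the other three form a path $u,\,v,\,u-r$. In $B(F)$ the links form a path $u,\,v,\,u-r,\,s$. In particular a quadruple has a well-defined type $A$ or $B$. By a \emph{sign change} of a point of $\R^5$ we mean the negation of $(a,b,c)$, of $(m,n)$, of both, or of neither.

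\begin{lem}\label{criterion}
A reduced quadruple comes from exactly one reduced cell. Moreover, for any frame $F$ of $\Lambda$:

\smallskip\noindent
(A) Apply to $x(F)$ the sign change which makes $a,m>0$. Then $A(F)$ is reduced if and only if, after replacing $(b,c,n)$ by $(b+jm,c+jm,n-ja)$ for some $j\in\Z$, we have
$$a<b<a+m,\qquad a<c<a+m,\qquad n<m<n+a.$$
(B) The quadruple $B(F)$ is reduced if and only if some sign change of $x(F)$ satisfies
$$a<b<c<a+n,\quad n<m<n+b,\qquad\text{or}\qquad c<b<a<c+m,\quad m<n<m+b.$$
Each of these two alternatives implies $b,m,n>0$.
\end{lem}

\Pf Suppose that $F'=(u',v',r',s')$ has the same quadruple of type $A$ as $F$. The links show that $v'=\pm v$ and that $u'$ is one of $\pm u,\pm(u-r)$. The vector $r'=\pm r$ is determined by $u'$, and then $s'$ is determined modulo $\Z r$. So these frames are the $\pm\tau^j\iota^k\sigma^lF$ with $j\in\Z$ and $k,l\in\{0,1\}$. By (\ref{moves}), the eight choices of $(\eta,k,l)$ produce exactly once each combination of a sign change with a possible exchange of $b$ and $c$. For the resulting point to lie in $\CC_A$ we need $a,m>0$, which fixes the sign change, then $b<c$, which fixes the exchange, and then $a<b<a+m$, which fixes $j$. This proves (A) and the uniqueness for type $A$.

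For type $B$, the vector $u'$ is one of the two ends of the path, and once $u'$ and the sign of $v'$ are chosen the frame is determined. So the frames are the $\pm\iota^k\rho^lF$, and the eight choices of $(\eta,k,l)$ produce the sign changes of $(a,b,c,m,n)$ and of $(c,b,a,n,m)$. At most one of them has $b>0$ and $m>n>0$. This proves (B) and the uniqueness for type $B$. \EPf

\noindent{\em Proof of Proposition~\ref{pairing}}. A face contains $0$, $1$ or $2$ linked pairs. In each case we list the quadruples which contain it, and show that either none of them is reduced or exactly one on each side is.

\medskip
{\bf Faces with no link:} The face is $\{r,u,u-r\}$ for some frame $F$, and after applying $\sigma$ if necessary we may assume that $m>0$. Let $\mathcal F$ be the set of frames of $\Lambda$ with the same $u$, $r$ and $\varepsilon$ as $F$. These are the frames
$$(u,\ v+j_1u+j_2r,\ r,\ s+j_2u+j_3r),\qquad j_1,j_2,j_3\in\Z,$$
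and their triples $(a,b,c)$ differ from that of $F$ by $m(j_1,\,j_3,\,j_1+j_3+2j_2)$. So a frame in $\mathcal F$ is determined by its triple, and the triples that occur differ from that of $F$ by $m$ times an arbitrary integer vector with even sum.

A quadruple containing the face has type $A$, and its fourth vertex is linked to exactly two of $r,u,u-r$. As $\gamma$ permutes these three vectors cyclically up to sign, the quadruple is $A(\gamma^kF')$ with $F'\in\mathcal F$ and $k\in\{0,1,2\}$. The frame $\gamma^kF'$ is unique up to a power of $\tau$. By Lemma~\ref{criterion}, the reduced quadruples containing the face correspond bijectively to the frames $\gamma^kF'$ whose coordinates $(a',b',c',m,n')$ satisfy one of
\begin{align}
a'<b',c'<a'+m,\qquad &0<m-n'<a', \label{pos}\\
a'-m<b',c'<a',\qquad &0<m-n'<-a'. \label{neg}
\end{align}
In the coordinate $\xi(y)=[y,u]/[y,r]$ on $\PP^1(\C)$ the face is $\{\infty,0,1\}$, and $\xi(v)=p/a$. Passing from $F$ to $\gamma F$ replaces $\xi$ by $1/(1-\xi)$, which preserves the two half-planes. Hence the side of the fourth vertex is given by the sign of $a'$, and (\ref{pos}) and (\ref{neg}) describe opposite sides.

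Arrange the elements of $a+m\Z$, $b+m\Z$ and $c+m\Z$ in one increasing sequence $(t_j)_{j\in\Z}$, so that $t_{j+3}=t_j+m$. A triple of diameter less than $m$ consists of three consecutive terms, and shifting them by one step adds $m$ to their sum. After renumbering, the frames in $\mathcal F$ whose triples have diameter less than $m$ are therefore the frames $F_j$ with entries $t_{2j},t_{2j+1},t_{2j+2}$, for $j\in\Z$. Let $f_j$ be the value of $m-n$ at $F_j$. The passage from $F_j$ to $F_{j+1}$ keeps $t_{2j+2}$ and adds $m$ to the other two entries. Up to a cyclic permutation this is the effect of $\tau$, so
$$f_{j+1}=f_j+t_{2j+2}.$$
In (\ref{pos}) we must have $a'=t_{2j}$, and the condition becomes $f_{j-1}<0<f_j$. In (\ref{neg}) we must have $a'=t_{2j+2}$, and the condition becomes $f_{j+1}<0<f_j$. The sequence $(f_j)$ is convex, never vanishes, and tends to $+\infty$ in both directions. So each condition holds for exactly one $j$ if the sequence takes a negative value, and for no $j$ otherwise.

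\medskip
{\bf Faces with one link:} Using $\sigma$, $\rho$ and the frame $(u,v,s,-r)$, we see that the face is $\{u,v,r\}$ for some frame $F$. Using $\iota$ and $F^-=(u,v,-r,-s)$ we may assume that $a,m>0$. The fourth vertex of a quadruple containing the face is one of
\begin{equation}\label{lists}
u-r,\quad v-r,\quad u-s,\quad v+s;\qquad\qquad u+r,\quad v+r,\quad u+s,\quad v-s,
\end{equation}
where we allow $F$ to be replaced by any $\tau^jF$. Indeed for type $A$ the fourth vertex differs from $u$ or $v$ by $\pm r$, and for type $B$ it is linked to $r$ and to exactly one of $u,v$, with $\omega=\pm1$.

We use $h$ in place of $c=a+b-h$; note that $\tau$ fixes $a$, $m$ and $h$. The frames $(v,u,r,-s)$ and $(u,v,s,-r)$ have $(a,b,h,m,n)$ equal to $(m,n,-h,a,b)$ and $(-n,-m,h,b,a)$ respectively. The first four vertices in (\ref{lists}) belong to the quadruples
$$A(F),\qquad A(v,u,r,-s),\qquad B(u,v,s,-r),\qquad B(v,u,-s,-r).$$
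By Lemma~\ref{criterion} these are reduced under the following conditions, where the first two are required for some $\tau^jF$:
$$\begin{array}{l@{\qquad}l@{\qquad}l@{\qquad}l@{\qquad}l}
(1) & u-r: & a<b<a+m, & n<m<n+a, & b-m<h<b;\\
(2) & v-r: & b<a<b+m, & m<n<m+a, & -n<h<a-n;\\
(3) & u-s: & a<b<a+m, & n<m, & -n<h<a-m,\quad\text{or}\\
(4) & u-s: & b<a<b+m, & m<n, & -m-b<h<-n;\\
(5) & v+s: & b<a, & m<n<m+a, & a-m<h<b,\quad\text{or}\\
(6) & v+s: & a<b, & n<m<n+a, & b<h<n+a.
\end{array}$$
Lines (3) and (4) imply $b>0$, and lines (5) and (6) imply $n>0$. In the coordinate $\zeta(y)=[y,v]/[y,u]$ the circle through the face is the real line, and
$$\zeta(u\mp r)=\frac{a\mp p}{m},\qquad \zeta(v\mp r)=\frac a{m\pm p},\qquad \zeta(u\mp s)=-\frac{n\pm p}{b},\qquad\zeta(v\pm s)=-\frac n{b\mp p}.$$
So all reduced quadruples from the first half of (\ref{lists}) lie on the side $\varepsilon\,{\rm Im}\,\zeta<0$.

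Each of lines (1), (3), (6) implies
\begin{equation}\label{star}
a<b<a+m,\qquad n<m<n+a.
\end{equation}
Each of lines (2), (4), (5) implies $b<a<b+m$ and $m<n<m+a$, which is (\ref{star}) for $\tau F$. At most one frame $\tau^jF$ satisfies (\ref{star}), and if there is none then none of these quadruples is reduced. Otherwise take this frame as $F$, and apply lines (2), (4), (5) to $\tau^{-1}F$, that is, with $(b-m,n+a)$ in place of $(b,n)$. In the order (4), (2), (3), (5), (1), (6), the six conditions say that $h$ lies in
$$(-b,\,-n-a),\quad(-n-a,\,-n),\quad(-n,\,a-m),\quad(a-m,\,b-m),\quad(b-m,\,b),\quad(b,\,n+a).$$
By (\ref{star}) the middle four intervals are nonempty, and exactly one of the outer two is. So the first half of (\ref{lists}) contributes one reduced quadruple if $|h|<\max(b,n+a)$, and none otherwise.

The second half of (\ref{lists}) is the first half for the frame $F^-$. Up to an overall sign, the coordinates of $F^-$ are those of $F$ with $h$ replaced by $-h$. Neither (\ref{star}) nor the bound on $|h|$ is affected by this, so the second half contributes the same number of reduced quadruples. By the formulas for $\zeta$ they lie on the side $\varepsilon\,{\rm Im}\,\zeta>0$.

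\medskip
{\bf Faces with two links:} Using $\rho$, the face is $\{u,v,u-r\}$ for some frame $F$, and using $\iota$ and $\sigma$ we may assume that $a,m>0$. The only quadruple of type $A$ containing it is $A(F)$. In a quadruple of type $B$ the fourth vertex is linked to exactly one of $u,u-r$ and not to $v$. So, again allowing $F$ to be replaced by any $\tau^jF$, the quadruples are $A(F)$, $B(F)$ and $B(\sigma F)$, with fourth vertices $y=r$, $s$ and $s+v$. Using $p^2=hp-ab-mn$, we find that ${\rm cr}(u,v,y,u-r)$ is respectively
$$1-\frac pa,\qquad \frac{b(p-a)}{mn},\qquad 1+\frac{cp}{mn}.$$
We may therefore label the sides of the three quadruples by the signs of $-a$, $bmn$ and $cmn$. Exchanging $b$ and $c$ exchanges both the sides and the reducedness criteria of $B(F)$ and $B(\sigma F)$, so we may assume that $b<c$. By Lemma~\ref{criterion} the reduced quadruples are then as follows, where the first condition is required for some $\tau^jF$:
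$$\begin{array}{l@{\qquad}l@{\qquad}l@{\qquad}l}
A(F): & a<b<c<a+m, & n<m<n+a & (\text{side }-);\\
B(F): & a<b<c<a+n, & n<m<n+b & (\text{side }+);\\
B(\sigma F): & b<c<a<b+m, & m<n<m+c & (\text{side }+),\quad\text{or}\\
B(\sigma F): & b<c<a<b+n, & n<m<n-c & (\text{side }-).
\end{array}$$
The inequalities $a<b<c<a+m$ hold for $F$ in the first two lines, and for $\tau F$ in the last two. At most one frame $\tau^jF$ satisfies them, and if there is none then no quadruple is reduced. Otherwise take this frame as $F$, apply the last two lines to $\tau^{-1}F$, and put $f=m-n$ and $\lambda=a+m-c>0$. The four conditions become
$$0<f<a,\qquad 0<f<\min(b,\lambda),\qquad \lambda<f<a,\qquad a<f<\min(b,\lambda),$$
with sides $-,+,+,-$. If $\lambda<a$, each side carries one reduced quadruple when $0<f<a$ and none otherwise. If $\lambda>a$, each side carries one when $0<f<\min(b,\lambda)$ and none otherwise. \EPf

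\section{Volumes of Bianchi orbifolds}

From now on $-d$ is a negative discriminant, $\OO$ is the quadratic order of discriminant $-d$, $K$ is its field of fractions and $\Gamma=\PSL(2,\OO)$. For $X\in\{A,B\}$, let $R_X(d)$ be the set of primitive nondegenerate points $x\in\Z^5\cap\CC_X$ with $Q(x)=d$. It is finite by Lemma~\ref{compact}. The results of this section are the following.

\begin{thm}\label{volume}
For every negative discriminant $-d$,
$$\vol(\Gamma\backslash\Hyp)=\frac16\sum_{X\in\{A,B\}}\ \sum_{x\in R_X(d)}w_X(x)\,D(z_X(x)).$$
\end{thm}

\begin{cor}\label{zeta}
Formula (\ref{main}) holds for every imaginary quadratic field. That is, if $-d$ is the discriminant of $K$, then
$$\zeta_K(2)=\frac{2\pi^2}{3\,d^{3/2}}\sum_{X\in\{A,B\}}\ \sum_{x\in R_X(d)}w_X(x)\,D(z_X(x)).$$
\end{cor}

The corollary follows from Theorems~\ref{humbert} and \ref{volume}. Note that the integer values of $-Q$ are congruent to $0$ or $1$ modulo $4$, so when $-d$ is fundamental every integer solution of (\ref{quadric}) is primitive.

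\medskip
{\bf The multiplicity of a generic lattice:}

\begin{prop}\label{degree}
There is an integer $\kappa$, independent of $d$, with the following property. For every symplectic lattice $\Lambda$ and almost every $g\in G$, each point of $\Hyp$ which is not on the boundary of the hull of a reduced cell of $g\Lambda$ lies in the hulls of exactly $\kappa$ such cells.
\end{prop}

\Pf Suppose that $g\Lambda$ is generic. The hulls of its reduced cells form a locally finite family of ideal tetrahedra, by Lemma~\ref{finite}. Two points which lie on no face can be joined by a path which avoids all edges and all intersections of non-coplanar faces, and which crosses the faces transversally. At each crossing, Proposition~\ref{pairing} matches the tetrahedra that the path leaves with those that it enters. So the number of tetrahedra containing such a point is an integer $\kappa(g\Lambda)$ which depends only on the lattice.

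For a fixed ball $\Omega\subset\Hyp$, the number $\kappa(g\Lambda)\vol(\Omega)$ is the sum of $\vol(\Omega\cap\Hull(gC))$ over the cells $C$ for which $gC$ is reduced. Hence $\kappa(g\Lambda)$ is a measurable function on $G/{\rm Stab}(\Lambda)\simeq{\rm Sp}(4,\R)/{\rm Sp}(4,\Z)$. It is invariant under $\SL(2,\C)$, which preserves coordinates and moves hulls by isometries. By Theorem~\ref{moore} it is almost everywhere constant.

The constant does not depend on $\Lambda$, because $G$ is transitive on symplectic lattices. Nor does it depend on $d$: multiplying all vectors by $t>0$ replaces $d$ by $t^4d$ and $x$ by $t^2x$, and changes neither the hulls nor the property of being reduced. \EPf

{\bf Specialization:} The lattices that interest us are not generic, and many of their cells lie on the walls of the cones. The next lemma transfers identities from nearby generic lattices, and explains the role of the weights.

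\begin{lem}\label{special}
Let $\Lambda$ be any symplectic lattice, and let $\varphi$ be a finitely supported real function on its cells which vanishes on the degenerate reduced cells. Suppose that
$$\sum_{C\,:\ gC\ {\rm reduced}}\varphi(C)=c_0$$
for almost every $g$ in a neighborhood of the identity of $G$. Then $\sum\varphi(C)\,w(C)=24c_0$, where the sum is over the nondegenerate reduced cells of $\Lambda$.
\end{lem}

\Pf Fix a frame $F_0$ of $\Lambda$ with $\varepsilon=1$, and put $x_0=x(F_0)$. The cones are closed, so a cell which is not reduced remains so for $g$ near the identity. Let $C=(\pm F,\eta,X)$ be reduced and nondegenerate, and let $S_C$ consist of those forms $\ell_j\circ\eta M_F$ which vanish at $x_0$, with $M_F$ as in (\ref{linear}). Since $\eta M_F$ preserves $Q$, the set $S_C$ is admissible and has solid angle $w(C)/24$. For $g$ near the identity, $gC$ is reduced if and only if $x(gF_0)$ lies in the cone defined by $S_C$. Write $\mathbf 1_C$ for the indicator function of this cone.

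Since $g\mapsto x(gF_0)$ is the projection of a product, the hypothesis gives $\sum\varphi(C)\mathbf 1_C=c_0$ almost everywhere near $x_0$ in $\mathcal Q$. Each $\mathbf 1_C$ is invariant under positive scalars, so this holds almost everywhere near $x_0$ in $\R^5$. Each $\mathbf 1_C$ is also invariant under translation by $x_0$, so the identity holds almost everywhere near $0$, and hence on $\R^5$. We conclude by Lemma~\ref{additive}. \EPf

{\bf The frames of $\OO^2$:} Put $\vartheta=(d+i\sqrt d)/2$, so that $\OO=\Z+\Z\vartheta$. The vectors $(1,0)$, $(0,\vartheta)$, $(0,1)$, $(\bar\vartheta,0)$ form a frame, so $\OO^2$ is a symplectic lattice.

\begin{lem}\label{orbits}
The map $F\mapsto(\varepsilon,x(F))$ is a bijection from the set of $\SL(2,\OO)$-orbits of frames of $\OO^2$ to the set of pairs $(\varepsilon,x)$ with $x\in\Z^5$ primitive and $Q(x)=d$.
\end{lem}

\Pf For a frame of $\OO^2$, the numbers $a,b,m,n$ and $h=p+\bar p$ lie in $\OO\cap\R=\Z$. If an integer $k$ divides all of them, then $p/k$ is an algebraic integer, with trace $h/k$ and norm $(ab+mn)/k^2$. Then $[e,e']/k$ is an algebraic integer for all $e,e'\in\OO^2$, and so $k=\pm1$. Thus $x(F)$ is primitive. By Lemma~\ref{coords}, two frames of $\OO^2$ with the same $(\varepsilon,x)$ differ by an element of $\SL(2,\C)$ which preserves $\OO^2$, that is, by an element of $\SL(2,\OO)$.

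Now let $(\varepsilon,x)$ be given. Since $h^2+d=4(ab+mn)$ we have $\OO=\Z[p]$. Take a frame with these coordinates and with $u,v\in K^2$, and let $M\subset K^2$ be its $\Z$-span. From (\ref{cramer}) we get
$$pr=au-mv,\qquad ps=-nu-bv,\qquad \bar pu=br-ms,\qquad\bar pv=-nr-as,$$
so $M$ is an $\OO$-module. The determinants of pairs of vectors of $M$ lie in $\OO$, and they generate the unit ideal because $x$ is primitive. For each maximal ideal $\mathfrak p$ there are thus $e,e'\in M$ with $[e,e']\notin\mathfrak p$, and by Cramer's rule they form a basis of $M_{\mathfrak p}$. Hence $M$ is projective of rank $2$, and the determinant identifies $\bigwedge^2_\OO M$ with $\OO$. Over a one-dimensional Noetherian domain, a projective module $M$ of rank $2$ is isomorphic to $\OO\oplus\bigwedge^2M$ (\cite{Se}). So $M$ has an $\OO$-basis, which we can take of determinant $1$, and an element of $\SL(2,K)$ carries our frame to a frame of $\OO^2$. \EPf

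Consequently $\Gamma$ acts freely on the cells of $\OO^2$, and each $x\in R_X(d)$ corresponds to exactly four orbits of nondegenerate reduced cells, one for each choice of $(\varepsilon,\eta)$.

\medskip
\noindent{\em Proof of Theorem~\ref{volume}}. Let $\Lambda=\OO^2$, and let $P\in\Hyp$ lie on none of the countably many planes spanned by three points of $\PP^1(K)$. Apply Lemma~\ref{finite} to $\Omega=\{P\}$ and a compact neighborhood $U$ of the identity, and let $\mathcal S$ be the resulting finite set of cells. Put $\varphi(C)=1$ if $C\in\mathcal S$ and $P\in\Hull(C)$, and $\varphi(C)=0$ otherwise. The hull of a degenerate cell lies in one of the excluded planes, so $\varphi$ vanishes on such cells.

For each $C\in\mathcal S$ the point $P$ is either interior or exterior to $\Hull(C)$, and the same alternative holds for $\Hull(gC)$ when $g$ is close to the identity. By Proposition~\ref{degree}, the hypothesis of Lemma~\ref{special} then holds with $c_0=\kappa$. Therefore
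$$\sum_Cw(C)\,\mathbf 1_{\Hull(C)}=24\kappa\qquad\text{almost everywhere on }\Hyp,$$
where the sum is over all nondegenerate reduced cells of $\OO^2$. We integrate this over a fundamental domain for $\Gamma$. By (\ref{shape}) and the count of orbits above,
\begin{equation}\label{kappa}
4\sum_X\sum_{x\in R_X(d)}w_X(x)\,D(z_X(x))=24\,\kappa\,\vol(\Gamma\backslash\Hyp).
\end{equation}

It remains to show that $\kappa=1$, and for this we take $d=3$. By Lemma~\ref{compact}, $R_B(3)$ is empty and every point of $R_A(3)$ has $a=m=1$. Then $Q=4n+3+2(b+c-2)-(c-b)^2$ with $n\in\{0,1\}$ and $1\leqslant b\leqslant c\leqslant2$, and this equals $3$ only at $(1,1,1,1,0)$. At that point $\ell_1,\ell_2,\ell_5$ vanish, so its weight is $1$, and $z_A=e^{\pi i/3}$. The duplication formula for $D$, together with (\ref{cyclo}), gives
$$D(e^{\pi i/3})=\tfrac32D(e^{2\pi i/3})=\tfrac{3\sqrt3}4L(2,\chi).$$
By Theorem~\ref{humbert} the volume is $\frac{\sqrt3}8L(2,\chi)$. Substituting in (\ref{kappa}) gives $\kappa=1$. \EPf

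\section{The Bloch group and $K_3$}

For a number field $E$, let $\mathcal B(E)$ denote the Bloch group with rational coefficients. It consists of the rational combinations $\sum n_j[z_j]$, with $z_j\in E\setminus\{0,1\}$, which satisfy $\sum n_j\,z_j\wedge(1-z_j)=0$ in $\bigwedge^2(E^\times\otimes\Q)$, taken modulo the five-term relation. Consider the combination with integer coefficients
$$\beta_d=\sum_{X\in\{A,B\}}\ \sum_{x\in R_X(d)}w_X(x)\,\Bigl(\bigl[z_X(x)\bigr]-\bigl[\,\overline{z_X(x)}\,\bigr]\Bigr).$$

\begin{thm}\label{bloch}
For every negative discriminant $-d$, the combination $\beta_d$ defines a nonzero element of $\mathcal B(K)$, and $D(\beta_d)=12\,\vol(\Gamma\backslash\Hyp)$.
\end{thm}

To interpret this in $K$-theory we recall two known results. First, by \cite{Bl}, \cite{Bo} and \cite{Su}, the space $\mathcal B(E)$ is isomorphic to $K_3(\OO_E)\otimes\Q$, and an element is determined by the values of $D$ on its images under the complex embeddings of $E$. Under the isomorphism, Beilinson's regulator ${\rm reg}$, with values in $i\R$, corresponds to a nonzero rational multiple of $iD$. For $E=K$ both spaces are lines, and we normalize the isomorphism so that ${\rm reg}=iD$. Second, let $\xi_K$ generate $K_3(\OO_K)$ modulo torsion, and put $R_2(K)=|{\rm reg}\,\xi_K|/2\pi$. Then the precise form of Lichtenbaum's conjecture established in Section 2 of \cite{BJGRY} states that
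\begin{equation}\label{licht}
\zeta_K'(-1)=-\tfrac1{12}\,|K_2(\OO_K)|\,R_2(K).
\end{equation}

\begin{cor}\label{kthree}
Let $-d$ be the discriminant of $K$. Then:

\smallskip\noindent
(1) $\beta_d=\pm|K_2(\OO_K)|\cdot\xi_K$ in $K_3(\OO_K)\otimes\Q$.

\smallskip\noindent
(2) $\beta_d=\frac d2\sum_{k=1}^{d-1}\chi(k)\,[e^{2\pi ik/d}]$ in $\mathcal B(\Q(e^{2\pi i/d}))$.
\end{cor}

Part (1) says that $\beta_d$ has, up to sign, the same class as the element obtained from the Voronoi tessellation in \cite{BJGRY}. Part (2) says that $\beta_d$ is an explicit descent of the cyclotomic element to $K$.

\medskip
\noindent{\em Proof of Theorem~\ref{bloch}}. The value of $D(\beta_d)$ is given by Theorem~\ref{volume}, so we only have to verify the condition in $\bigwedge^2(K^\times\otimes\Q)$. We first show that the weighted reduced cells of $\Lambda=\OO^2$ form a cycle.

We work with alternating chains on the set $\PP^1(K)$, so that a simplex with a repeated vertex is zero. Let $T$ be an ordered triple of distinct points of $\PP^1(K)$. For a cell $C=(\pm F,\eta,X)$, let $\varphi_T(C)$ be the coefficient of $T$ in the boundary of $o(C)$ times the simplex on $\PP^1(K)$ defined by $X(F)$. It vanishes on degenerate reduced cells.

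Let $U$ be a small compact neighborhood of the identity in $G$. If $\varphi_T(C)\neq0$ and $g\in U$, then three vertices of $gC$ lie close to the three points of $T$, so $\Hull(gC)$ meets a fixed compact set. By Lemma~\ref{finite}, only finitely many cells with $\varphi_T(C)\ne0$ become reduced under some $g\in U$, and we discard the others. Suppose that $g\in U$ and that $g\Lambda$ is generic. By Proposition~\ref{pairing}, each triple of vectors of $\Lambda$ lying above $T$ is carried by $g$ into either no reduced cell or two reduced cells. In the second case the two tetrahedra lie on opposite sides of the face, and the signs $o(C)$ orient both of them positively, so they induce opposite orientations on it. Hence the sum of $\varphi_T(C)$ over the cells with $gC$ reduced is zero. Lemma~\ref{special} now gives
\begin{equation}\label{cycle}
\sum_Cw(C)\,\varphi_T(C)=0\qquad\text{for every }T,
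\end{equation}
where here and below $C$ runs over nondegenerate reduced cells.

The rest is the standard passage from a cycle to an element of the Bloch group (compare \cite{NY}, \cite{DZ}). An element of $\SL(2,\OO)$ which preserves a line in $K^2$ acts on it by a unit of $\OO_K$, that is, by a root of unity. We can therefore lift the points of $\PP^1(K)$ to vectors in $K^2$, equivariantly up to roots of unity. For distinct points $q_j,q_l$, let $(jl)$ be the class in $K^\times\otimes\Q$ of the determinant of their lifts, and put
$$\mu(q_0,q_1,q_2)=(01)\wedge(12)+(12)\wedge(02)+(02)\wedge(01).$$
This function is alternating and $\Gamma$-invariant. If $z$ is the cross-ratio of $q_0,\dots,q_3$, then in additive notation $z=(02)+(13)-(03)-(12)$ and $1-z=(01)+(23)-(03)-(12)$. Expanding gives
$$z\wedge(1-z)=-\sum_{j=0}^3(-1)^j\mu(q_0,\dots,\widehat{q_j},\dots,q_3).$$

Let $z_C$ be the cross-ratio of a cell $C$. The product $\varphi_T(C)\mu(T)$ does not depend on the ordering of $T$ and is $\Gamma$-invariant. The group $\Gamma$ acts freely on cells, and acts on unordered triples with finite stabilizers $\Gamma_T$. Summing over the orbits of pairs $(C,T)$ in two ways, we obtain
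$$\sum_{C\bmod\Gamma}w(C)\,o(C)\ z_C\wedge(1-z_C)=-\sum_{T\bmod\Gamma}\frac{\mu(T)}{|\Gamma_T|}\sum_Cw(C)\,\varphi_T(C),$$
which vanishes by (\ref{cycle}). Finally, by (\ref{shape}) and Lemma~\ref{orbits}, we have $\sum_{C\bmod\Gamma}w(C)\,o(C)\,[z_C]=2\beta_d$. \EPf

\noindent{\em Proof of Corollary~\ref{kthree}}. The functional equation gives $\zeta_K'(-1)=-d^{3/2}\zeta_K(2)/8\pi^3$. By Theorems~\ref{humbert} and \ref{bloch} and by (\ref{licht}),
$$D(\beta_d)=\frac{3\,d^{3/2}\zeta_K(2)}{\pi^2}=-24\pi\,\zeta_K'(-1)=2\pi\,|K_2(\OO_K)|\,R_2(K),$$
which proves (1). This value also equals $\frac12d^{3/2}L(2,\chi)$, so by (\ref{cyclo}) the function $D$ agrees on the two sides of (2). The automorphism $e^{2\pi i/d}\mapsto e^{2\pi ij/d}$ multiplies both sides by $\chi(j)$. So $D$ agrees on their images under every complex embedding, and (2) follows. \EPf

\section{Appendix: the formula for small discriminants}

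Table~\ref{examples} lists the sets $R_A(d)$ and $R_B(d)$ for the first six imaginary quadratic fields; the last of these has class number $2$. The final column is the resulting value of $\frac16\sum w_X(x)D(z_X(x))$, which is the covolume of $\PSL(2,\OO_K)$.

\begin{table}[ht]
\centering
{\small\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$d$ & $X$ & $(a,b,c,m,n)$ & $w_X$ & $z_X$ & volume\\
\hline
3 & $A$ & $(1,1,1,1,0)$ & 1 & $(1+i\sqrt3)/2$ & 0.1692\\
\hline
4 & $A$ & $(1,1,2,1,0)$ & 1 & $i$ & 0.3053\\
 & $B$ & $(0,1,1,1,1)$ & 1 & $i$ & \\
\hline
7 & $A$ & $(1,1,1,1,1)$ & 2 & $(1+i\sqrt7)/2$ & 0.8889\\
 & $A$ & $(1,2,2,1,0)$ & 2 & $(1+i\sqrt7)/2$ & \\
 & $B$ & $(1,1,1,1,1)$ & 2 & $(-1+i\sqrt7)/2$ & \\
\hline
8 & $A$ & $(1,1,2,1,1)$ & 3 & $i\sqrt2$ & 1.0038\\
 & $A$ & $(2,2,2,1,-1)$ & 1 & $(1+i\sqrt2)/2$ & \\
 & $B$ & $(0,1,1,2,1)$ & 2 & $i\sqrt2/2$ & \\
 & $B$ & $(1,1,2,1,1)$ & 1 & $-1+i\sqrt2$ & \\
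\hline
11 & $A$ & $(1,2,2,1,1)$ & 3 & $(1+i\sqrt{11})/2$ & 1.3826\\
 & $A$ & $(2,2,3,1,-1)$ & 1 & $(1+i\sqrt{11})/4$ & \\
 & $A$ & $(1,1,1,2,1)$ & 1 & $(1+i\sqrt{11})/2$ & \\
 & $A$ & $(1,1,3,2,1)$ & 1 & $(-1+i\sqrt{11})/2$ & \\
 & $B$ & $(1,1,1,2,1)$ & 2 & $(-1+i\sqrt{11})/4$ & \\
 & $B$ & $(1,2,2,1,1)$ & 1 & $-1+i\sqrt{11}$ & \\
 & $B$ & $(-1,1,1,2,2)$ & 1 & $(1+i\sqrt{11})/8$ & \\
\hline
15 & $A$ & $(2,2,3,1,0)$ & 4 & $(1+i\sqrt{15})/4$ & 3.1386\\
 & $A$ & $(1,2,2,2,1)$ & 6 & $(1+i\sqrt{15})/2$ & \\
 & $A$ & $(2,2,3,2,0)$ & 4 & $(1+i\sqrt{15})/4$ & \\
 & $B$ & $(1,2,2,2,1)$ & 4 & $(-1+i\sqrt{15})/2$ & \\
 & $B$ & $(0,1,2,2,2)$ & 4 & $(-1+i\sqrt{15})/8$ & \\
\hline
\end{tabular}}
\caption{The terms of (\ref{main}) for $d\leqslant15$}\label{examples}
\end{table}

\clearpage
\begin{thebibliography}{BJGRY}

\bibitem[ABMP]{ABMP} S. Alexandrov, S. Banerjee, J. Manschot, B. Pioline, \emph{Indefinite theta series and generalized error functions}. Selecta Math. 24 (2018); arXiv:1606.05495.

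\bibitem[Ba]{Ba} C. Bavard, \emph{Systole et invariant d'Hermite}. J. Reine Angew. Math. 482 (1997), 93--120.

\bibitem[Bh]{Bh} M. Bhargava, \emph{Higher composition laws I}. Ann. of Math. 159 (2004), 217--250.

\bibitem[Bi]{Bi} L. Bianchi, \emph{Sui gruppi di sostituzioni lineari con coefficienti appartenenti a corpi quadratici immaginari}. Math. Ann. 40 (1892), 332--412.

\bibitem[Bl]{Bl} S. Bloch, \emph{Higher regulators, algebraic $K$-theory, and zeta functions of elliptic curves}. CRM Monograph Series 11, Amer. Math. Soc., 2000.

\bibitem[Bo]{Bo} A. Borel, \emph{Cohomologie de ${\rm SL}_n$ et valeurs de fonctions z\^eta aux points entiers}. Ann. Scuola Norm. Sup. Pisa 4 (1977), 613--636.

\bibitem[BB]{BB} J. M. Borwein, D. J. Broadhurst, \emph{Determinations of rational Dedekind-zeta invariants of hyperbolic manifolds and Feynman knots and links}. arXiv:hep-th/9811173.

\bibitem[BJGRY]{BJGRY} D. Burns, R. de Jeu, H. Gangl, A. D. Rahm, D. Yasaki, \emph{Hyperbolic tessellations and generators of $K_3$ for imaginary quadratic fields}. Forum Math. Sigma 9 (2021), e40.

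\bibitem[Cr]{Cr} J. E. Cremona, \emph{Hyperbolic tessellations, modular symbols, and elliptic curves over complex quadratic fields}. Compositio Math. 51 (1984), 275--324.

\bibitem[DZ]{DZ} J. L. Dupont, C. K. Zickert, \emph{A dilogarithmic formula for the Cheeger--Chern--Simons class}. Geom. Topol. 10 (2006), 1347--1372.

\bibitem[EGM]{EGM} J. Elstrodt, F. Grunewald, J. Mennicke, \emph{Groups acting on hyperbolic space}. Springer, 1998.

\bibitem[FK]{FK} J. Funke, S. Kudla, \emph{The case of an $N$-gon}. arXiv:2109.10979.

\bibitem[H]{H} G. Humbert, \emph{Sur la mesure des classes d'Hermite de discriminant donn\'e dans un corps quadratique imaginaire, et sur certains volumes non euclidiens}. C. R. Acad. Sci. Paris 169 (1919), 448--454.

\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Polynomials associated with finite cell-complexes}. J. London Math. Soc. (2) 4 (1971), 181--192.

\bibitem[MM]{MM} R. MacPherson, M. McConnell, \emph{Explicit reduction theory for Siegel modular threefolds}. Invent. Math. 111 (1993), 575--625.

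\bibitem[Me]{Me} L. Merel, \emph{Universal Fourier expansions of modular forms}. In: Lecture Notes in Math. 1585, Springer, 1994, 59--94.

\bibitem[Mo]{Mo} C. C. Moore, \emph{Ergodicity of flows on homogeneous spaces}. Amer. J. Math. 88 (1966), 154--178.

\bibitem[NY]{NY} W. D. Neumann, J. Yang, \emph{Bloch invariants of hyperbolic $3$-manifolds}. Duke Math. J. 96 (1999), 29--59.

\bibitem[Sa]{Sa} N. Sato, \emph{The enhanced polylogarithm conjecture in weight two for imaginary quadratic fields}. arXiv:2611.06002.

\bibitem[Se]{Se} J.-P. Serre, \emph{Modules projectifs et espaces fibr\'es \`a fibre vectorielle}. S\'eminaire Dubreil--Pisot 1957/58, expos\'e 23.

\bibitem[Si]{Si} C. L. Siegel, \emph{Berechnung von Zetafunktionen an ganzzahligen Stellen}. Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1969), 87--102.

\bibitem[Su]{Su} A. A. Suslin, \emph{$K_3$ of a field, and the Bloch group}. Proc. Steklov Inst. Math. 183 (1991), 217--239.

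\bibitem[Sw]{Sw} R. G. Swan, \emph{Generators and relations for certain special linear groups}. Adv. Math. 6 (1971), 1--77.

\bibitem[Y]{Y} D. Yasaki, \emph{Hyperbolic tessellations associated to Bianchi groups}. In: Algorithmic Number Theory (ANTS-IX), Springer, 2010; arXiv:0908.1762.

\bibitem[Z1]{Z1} D. Zagier, \emph{A Kronecker limit formula for real quadratic fields}. Math. Ann. 213 (1975), 153--184.

\bibitem[Z2]{Z2} D. Zagier, \emph{On the values at negative integers of the zeta-function of a real quadratic field}. Enseign. Math. 22 (1976), 55--95.

\bibitem[Z3]{Z3} D. Zagier, \emph{Hyperbolic manifolds and special values of Dedekind zeta-functions}. Invent. Math. 83 (1986), 285--301.

\bibitem[Z4]{Z4} D. Zagier, \emph{The dilogarithm function}. In: Frontiers in Number Theory, Physics, and Geometry II, Springer, 2007, 3--65.

\end{thebibliography}

\end{document}
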